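\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PV}{\mathrm{P.V.}\!}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Convex ancient solutions of the fractional mean curvature flow]
{Rigidity results for convex ancient solutions\\ of the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an unbounded convex ancient solution of the fractional mean
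curvature flow which contains no line moves by translation. This holds in
every dimension and for every order, with no assumption on noncollapsing,
curvature or asymptotic shape. In particular, White's conjecture on convex
eternal solutions, which is false for the classical flow, is true for the
fractional one.

The proof adapts the linearization argument used in~\cite{FV} for nonlocal
minimal cones: a directional derivative of the arrival time solves a linear
equation with positive kernel, and we show that it is constant.

We also construct a rotationally symmetric translating solution in every
dimension, and we determine all the unbounded convex ancient solutions in
the plane.
\end{abstract}

\maketitle

\section{Introduction}

Ancient solutions, that is, solutions defined for all sufficiently negative
times, are the models for the singularities of a geometric flow. For
unbounded convex solutions of the classical mean curvature flow, two
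questions have guided the theory:
\begin{itemize}
\item does the solution move by translation?
\item if so, which are the possible shapes?
\end{itemize}
Hamilton~\cite{Ham} proved that a strictly convex eternal solution
translates if its mean curvature attains its maximum in space and time, and
White~\cite{Whi} conjectured that nonflat convex eternal solutions always
translate. In this generality the conjecture is false, by the examples
of~\cite{BLT2}. Positive results require noncollapsing or cylindrical
asymptotics, see~\cite{BC,BL}, or are confined to curves, see~\cite{BLT1}.
For the second question we refer to~\cite{AW,Wan}.\medskip

Here we settle the first question for the fractional mean curvature flow:
{\em an unbounded convex ancient solution which contains no line is a
translating solution}. No further hypothesis is needed, and the statement is
valid {\em in all dimensions and for all orders}. We also settle the second
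question in the plane.\medskip

Let us fix the setting. Let $n\ge1$, $s\in(0,1)$ and $K(Z):=|Z|^{-n-1-s}$.
The fractional mean curvature~\cite{CRS} of a smooth set
$E\subset\R^{n+1}$ at $X\in\partial E$ is
$$ H(X):=\frac12\,\PV\int_{\R^{n+1}}\big(\chi_{E^c}(Y)-\chi_E(Y)\big)K(X-Y)\,dY .$$
We write $\nu$ for the outer unit normal. A {\em convex solution} on an
interval $I$ is a family of open convex sets
$\varnothing\ne E_t\ne\R^{n+1}$, $t\in I$, whose boundaries move with
velocity $-H\nu$. This is meant in the classical sense: near each of its
boundary points in $\R^{n+1}\times I$, the set $\{(X,t):X\in E_t\}$ is, up
to a rotation in space, the subgraph of a function $f(x,t)$ such that
$D^k_xf$ and $\partial_tD^k_xf$ are continuous for all $k$. The solution is
{\em ancient} if $\inf I=-\infty$, and {\em eternal} if $I=\R$. The flow is
invariant under the scaling $E_t\mapsto R^{-1}E_{R^{1+s}t}$.\medskip

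Weak solutions of this flow were introduced in~\cite{Imb,CS}. Smooth
solutions were studied in~\cite{SV} and constructed for short times
in~\cite{JL1}. Convexity is preserved by~\cite{CNR}, and the volume
preserving flow of convex bodies is treated in~\cite{CSV,JL2}. Entire
Lipschitz graphs and their self-similar solutions are the subject
of~\cite{CN2}, while compact shrinking solutions other than the ball are
constructed in~\cite{CN1,CN3}. We know of no earlier classification of
unbounded convex ancient solutions, nor of an earlier example of a convex
translating solution other than the halfspace.\medskip

Our main result reads as follows.

\begin{theorem}\label{MAIN}
Let $n\ge1$, $s\in(0,1)$, and let $E_t$ be a convex ancient solution in
$\R^{n+1}$ which is not a static halfspace. Then $\bigcup_tE_t=\R^{n+1}$,
and there is a linear subspace $V$, possibly $\{0\}$, for which one of the
following holds:
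\begin{itemize}
\item[(a)] $E_t=V\times F_t$, where $F_t\subset V^\perp$ is bounded;
\item[(b)] $E_t=V\times(F+tv)$, where $v\in V^\perp\setminus\{0\}$ and
$F\subset V^\perp$ is the supergraph, in the direction of $v$, of an entire
smooth convex function $u$ such that
$$ \lim_{|x|\to\infty}\frac{u(x)}{|x|}=+\infty\qquad\text{and}\qquad
u(x)\le C(1+|x|)^{1+s}.$$
\end{itemize}
\end{theorem}

In case (a), integrating the kernel along $V$ shows that $F_t$ moves by the
fractional mean curvature of $V^\perp$, up to a constant factor. It
therefore disappears in finite time, and we obtain the fractional version
of White's conjecture:

\begin{corollary}\label{WHITE}
Every convex eternal solution is a static halfspace or moves by translation.
\end{corollary}

Theorem~\ref{MAIN} also shows that no convex ancient solution is confined
to a slab, unlike the classical Grim Reaper. We do not classify the bounded
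solutions in (a). They need not be round, even when they are self-similar,
see~\cite{CN3}.\medskip

The second alternative does occur:

\begin{theorem}\label{BOWL}
For all $n\ge1$ and $s\in(0,1)$ there is a smooth, convex, radial function
$u:\R^n\to\R$ such that $\{x_{n+1}>u(x_1,\dots,x_n)+t\}$ is a solution.
\end{theorem}

For curves we obtain a complete list, which is the fractional counterpart
of the unbounded case of~\cite{BLT1}. We set
$\kappa:=\frac1s\int_\R(1+z^2)^{-\frac{2+s}2}\,dz$.

\begin{theorem}\label{PLANE}
Let $n=1$ and $s\in(0,1)$. Up to rigid motions, time translations and
scaling, the unbounded convex ancient solutions are exactly the static
halfplane, the shrinking strip $\{|2x|^{1+s}<-2(1+s)\kappa t\}$, and the
translating solution of Theorem~\ref{BOWL}. The latter satisfies
$$ u(x)=\Big(\frac{2^s}{(1+s)\kappa}+o(1)\Big)|x|^{1+s}\qquad\text{as }|x|\to\infty.$$
\end{theorem}

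The strategy for Theorem~\ref{MAIN} comes from Farina and
Valdinoci~\cite{FV}, who adapted an argument of De Giorgi~\cite{DG} to prove
that graphical nonlocal minimal cones are flat. There, a derivative of the
graph solves the linearized equation and is homogeneous of degree zero. It
thus attains its maximum, and the positivity of the kernel forces it to be
constant.

We apply this scheme to the arrival time of the flow. Two difficulties
arise. We have no monotonicity formula, so blow-down limits need not be
homogeneous. Moreover, the linearized equation degenerates in the regions
of high curvature, such as the tip of a translating solution. The first
difficulty is overcome by proving that the derivative grows more slowly
than every power, which is enough to replace homogeneity. The second one is
overcome by a barrier built from the curvature itself.\medskip

Section~\ref{OVER} collects estimates for convex solutions.
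Theorems~\ref{MAIN}, \ref{BOWL} and~\ref{PLANE} are proved in the three
following sections. An appendix contains the proof of an interior
regularity estimate.

\section{An overview on convex solutions}\label{OVER}

Unless otherwise stated, $c$ and $C$ are positive constants depending only
on $n$ and $s$. Balls of $\R^{n+1}$ and $\R^n$ are denoted by $B_r$ and
$B'_r$, and $dY$ is the surface measure in integrals over boundaries. We
recall that, for a convex set $A$,
\begin{equation}\label{CONV}
\mathcal H^n(\partial A\cap B_r(X))\le Cr^n,\qquad
|A\cap B_r(X)|\le Cr^n\,\mathrm{inradius}\big(A\cap B_r(X)\big).
\end{equation}

We use the comparison principle of~\cite{Imb}, applied to characteristic
functions, in the following form. If $E_t$ is a solution, $A_t$ is a smooth
family whose inward normal velocity is at least its fractional mean
curvature, and $\dist(A_{t_0},E_{t_0}^c)>0$, then $A_t\subseteq E_t$ for
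$t\ge t_0$. The sets may be unbounded. In particular, by comparison with
shrinking balls,
\begin{equation}\label{BALL}
B_r(Z)\subseteq E_t\quad\Longrightarrow\quad
B_{r/2}(Z)\subseteq E_{t'}\ \text{ for all }t'\le t+cr^{1+s}\text{ in }I.
\end{equation}

Let $E$ be smooth and convex, and $X\in\partial E$. For a unit vector
$\omega$ with $\omega\cdot\nu(X)<0$, let $\rho(\omega)\in(0,+\infty]$ be the
length of the chord of $E$ issuing from $X$ in the direction $\omega$.
Subtracting the tangent halfspace and using polar coordinates, one finds
the well-known formula
\begin{equation}\label{CHORD}
H(X)=\frac1s\int_{\{\omega\cdot\nu(X)<0\}}\rho(\omega)^{-s}\,d\omega .
\end{equation}
We also set
$$ \Q(X):=\int_{\partial E}\big(1-\nu(X)\cdot\nu(Y)\big)K(X-Y)\,dY.$$
The first claim of the next lemma says that convex sets are automatically
noncollapsed. This has no classical analogue. An inequality related to the
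third claim is proved in~\cite{CSV}.

\begin{lemma}\label{STATIC}
Let $E$ be smooth and convex, $X\in\partial E$ and $H(X)\le r^{-s}$. Then:
\begin{itemize}
\item[(i)] $E\cap B_r(X)$ contains a ball of radius $cr$;
\item[(ii)] for every $\sigma\in(0,1)$ there is $\varrho=\varrho(n,s,\sigma)>0$
such that, if $E\subseteq\{Z:(Z-Y)\cdot\nu'\le0\}$ with $|\nu'|=1$ and
$|Y-X|\le\varrho r$, then $|\nu'-\nu(X)|\le\sigma$;
\item[(iii)] $\Q(X)\ge cH(X)^{\frac{1+s}s}$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{CHORD}, $\rho\ge cr$ on half of the hemisphere. Hence
$|E\cap B_r(X)|\ge cr^{n+1}$, and (i) follows from~\eqref{CONV}.

Write $\nu=\nu(X)$. If $|\nu'-\nu|>\sigma$, every unit vector $\omega$ within
distance $\sigma/4$ of $(\nu'-\nu)/|\nu'-\nu|$ satisfies $\omega\cdot\nu<0$
and $\omega\cdot\nu'>\sigma/4$. For these directions
$\rho\le4\varrho r/\sigma$, so $H(X)\ge c\sigma^{n+s}(\varrho r)^{-s}$. This
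is impossible for small $\varrho$, which proves (ii).

If $\rho(\omega)<\infty$, let $Y:=X+\rho\omega$ and $m:=\omega\cdot\nu(Y)>0$.
Then $d\omega=m\rho^{-n}dY$ and
$$ 1-\nu\cdot\nu(Y)=\tfrac12|\nu(Y)-\nu|^2\ge\tfrac12\big(m+|\omega\cdot\nu|\big)^2
\ge2m|\omega\cdot\nu| .$$
Thus $\Q(X)\ge2\int|\omega\cdot\nu|\,\rho^{-1-s}d\omega$. As
$|\omega\cdot\nu|^{-s}$ is integrable, (iii) follows from~\eqref{CHORD} and
H\"older's inequality.
\end{proof}

Next comes a speed bound in the spirit of Tso~\cite{Tso}, see also~\cite{CSV}.
We prove it by comparison, so that no control at infinity is required.

\begin{lemma}\label{SPEED}
Let $E_t$ be a convex solution on $[t_0-r^{1+s},t_0]$, with
$B_r(Z)\subseteq E_{t_0}$. Then
$$ H(Y)\le Cr^{-1-s}\,(Y-Z)\cdot\nu(Y)\qquad\text{for all }Y\in\partial E_{t_0}.$$
\end{lemma}

\begin{proof}
Let $h$ be the fractional mean curvature of $B_{1/4}$. After scaling and
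translating, we have $r=1$, $Z=0$ and $t_0=\min\{1,1/(16h)\}$. For
$\mu\in(0,1/2)$ and $t\in[0,t_0]$, consider the smooth convex sets
$$ A_t:=(1-\mu)E_{(1-\mu)t}+\mu B_{\varrho(t)},\qquad
\varrho(t):=\frac12-\frac t{4t_0}.$$
A point of $\partial A_t$ has the form $(1-\mu)Y+\mu\varrho(t)\nu(Y)$, with
$Y\in\partial E_{(1-\mu)t}$. The inward velocity at this point is
$(1-\mu)^2H(Y)+\mu/(4t_0)$.

Let $\rho$ be the chord length of $E_{(1-\mu)t}$ at $Y$, and $\rho_B$ that of
$B_{1/4}$ at $\nu(Y)/4$. The chords of $A_t$ have length at least
$(1-\mu)\rho+\mu\rho_B\ge(1-2\mu)\rho+2\mu(\rho_B/2)$. By~\eqref{CHORD} and
the convexity of $\rho\mapsto\rho^{-s}$, the curvature of $A_t$ is at most
$(1-2\mu)H(Y)+4\mu h$, which does not exceed the velocity.

Since $A_0+\mu B_{1/2}\subseteq E_0$, comparison gives
$(1-\mu)E_{t_0-\mu t_0}\subseteq A_{t_0}\subseteq E_{t_0}$. Differentiating
this inclusion at $\mu=0$, we get $t_0H(Y)\le Y\cdot\nu(Y)$ on
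$\partial E_{t_0}$.
\end{proof}

The value of $H$ at a single point also controls the solution in a backward
neighborhood, as happens for noncollapsed classical flows in~\cite{HK}. The
proof is given in Appendix~\ref{APP}.

\begin{lemma}\label{REG}
Let $E_t$ be a convex solution on $[-2r^{1+s},0]$, with $0\in\partial E_0$,
$\nu(0)=e_{n+1}$ and $H(0)\le r^{-s}$. There is $c_0=c_0(n,s)\in(0,1/2)$
such that, for $-(c_0r)^{1+s}\le t\le0$, the set $E_t$ coincides in
$B'_{c_0r}\times(-c_0r,c_0r)$ with the subgraph of a function $f(\cdot,t)$.
Moreover, $|f|\le c_0r/2$ and, for all $k\ge0$,
$$ |D_x^{k+1}f|\le C_kr^{-k},\qquad |D_x^kH|\le C_kr^{-s-k}.$$
\end{lemma}

Now let $E_t$ be a convex ancient solution. If $H$ vanishes somewhere, then
the corresponding $E_{t}$ is a halfspace, by~\eqref{CHORD}. In this case,
\eqref{BALL} and Lemma~\ref{SPEED} with $r\to\infty$ give $H\equiv0$ at all
times. We exclude this case from now on, so that $H>0$.

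The boundaries are then disjoint, and we regard $H$ and $\nu$ as functions
on $\bigcup_t\partial E_t$. On this set we define the {\em arrival time}
$\tau$ and the {\em curvature scale} $\lambda$ by
$$ X\in\partial E_{\tau(X)},\qquad\lambda(X):=H(X)^{-1/s}.$$
Note that $\nabla\tau=-\nu/H$.

\begin{lemma}\label{SCALE}
For all $X,X'\in\bigcup_t\partial E_t$ and $r>0$,
\begin{gather}
\label{LIP}
\lambda(X')\le C\Big(\lambda(X)+|X-X'|+\big(\tau(X)-\tau(X')\big)_+^{\frac1{1+s}}\Big),\\
\label{TAIL}
\int_{\partial E_{\tau(X)}\cap B_r(X)}H(Y)\,dY\le Cr^nH(X).
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda':=\lambda(X')$. To prove~\eqref{LIP} we may assume that
$|X-X'|\le\lambda'$ and $\tau(X)-\tau(X')\le c(\lambda')^{1+s}$. By
Lemma~\ref{STATIC}(i) and~\eqref{BALL}, $E_{\tau(X)}\cap B_{2\lambda'}(X)$
contains a ball of radius $c\lambda'$. Lemma~\ref{SPEED} then gives
$H(X)\le C(\lambda')^{-s}$, as desired.

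For $r\le\lambda(X)$ the same argument shows that $H\le CH(X)$ in the domain
of integration of~\eqref{TAIL}, and we use~\eqref{CONV}. For $r>\lambda(X)$,
let $B_\varrho(Z)$ be a largest ball in $A:=E_{\tau(X)}\cap B_r(X)$, so that
$\varrho\ge c\lambda(X)$. By Lemma~\ref{SPEED}, the divergence theorem
and~\eqref{CONV}, the integral is at most
$$ C\varrho^{-1-s}\int_{\partial A}(Y-Z)\cdot\nu_A\,dY\le C\varrho^{-1-s}|A|
\le Cr^n\varrho^{-s}\le Cr^nH(X).\qedhere$$
\end{proof}

We say that the solution is {\em normalized} if $0\in I$, $0\in\partial E_0$
and $\lambda(0)\le1$. Any boundary point can be brought to this position by
translations and scaling. Moreover, the blow-downs $R^{-1}E_{R^{1+s}t}$, with
$R\ge1$, of a normalized solution are normalized. We set
$$ \D:=\bigcup_{t\le0}\partial E_t,\qquad b(X):=\sqrt{1+|X|^2}.$$

\begin{lemma}\label{SIZE}
For a normalized solution, $\D=\R^{n+1}\setminus E_0$ and
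\begin{equation}\label{GROW}
\dist(0,\partial E_t)\le C|t|^{\frac1{1+s}}\ \text{ for }t\le0,\qquad
|\tau|\le Cb^{1+s}\ \text{ and }\ \lambda\le Cb\ \text{ in }\D .
\end{equation}
Furthermore, for each $\theta\in(0,1)$ there are $c_\theta,C_\theta>0$ such that
\begin{equation}\label{EARLY}
X\in\D,\quad\lambda(X)\ge\theta|X|,\quad|X|\ge C_\theta
\quad\Longrightarrow\quad|\tau(X)|\ge c_\theta|X|^{1+s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d(t):=\dist(0,\partial E_t)$. The upper bound for $d$ follows
from~\eqref{BALL}, because $0\notin E_0$. By~\eqref{LIP}, at the points of
$\partial E_t$ closest to the origin we have
$\lambda\le C(1+|t|)^{1/(1+s)}$. Hence $-d'(t)\ge c(1+|t|)^{-s/(1+s)}$ for
almost every $t<0$, and so $|t|\le C(1+d(t))^{1+s}$. This gives
$\D=\R^{n+1}\setminus E_0$ and the bound for $\tau$. The bound for $\lambda$
then follows from~\eqref{LIP}.

Suppose that $\lambda(X)\ge r:=\theta|X|$ and $|\tau(X)|\le cr^{1+s}$. By
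Lemma~\ref{STATIC}(i) and~\eqref{BALL}, $E_0\cap B_r(X)$ contains a ball of
radius $cr$. Lemma~\ref{SPEED} yields
$1\le H(0)\le C\theta^{-1-s}|X|^{-s}$, which proves~\eqref{EARLY}.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}

If $E_t$ is unbounded, it contains a ray in some direction $e$. We study the
derivative $g:=\partial_e\tau$, and the proof rests on three facts:
\begin{itemize}
\item $g$ is nonnegative and solves the linearized equation;
\item because of its sign, $g$ grows more slowly than every positive power
of $|X|$;
\item for small $\gamma$, the oscillation of $g$ in $B_R$ divided by
$R^\gamma$ attains its maximum at some radius. At that scale, the positivity
of the kernel forces the oscillation to vanish.
\end{itemize}
Once $g$ is known to be constant, a translation in the direction $e$ has the
same effect as a translation in time, and the theorem follows.\medskip

We begin with the linearized equation. Let $E_t$ be normalized, and let
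$\partial_t:=-H\nu\cdot\nabla$ be the derivative along the flow. All surface
integrals are taken over $\partial E_{\tau(X)}$. Set
$$ J\phi(X):=\PV\int\big(\phi(Y)-\phi(X)\big)K(X-Y)\,dY+\Q(X)\phi(X).$$
Under a deformation with velocity $\xi$, the derivative of $H$ at the moving
point $X$ is
$$ -\PV\int\big(\xi(Y)-\xi(X)\big)\cdot\nu(Y)\,K(X-Y)\,dY,$$
see~\cite[Lemma~3.1]{JL1} and~\cite{SV}. With $\xi=-H\nu$ we get
$\partial_tH=JH$. With $\xi$ tangential we see that $J\nu$ is the tangential
gradient of $H$, which equals $\partial_t\nu$. These identities remain valid
for our unbounded sets: the part of $K$ away from the origin is smooth, and
the corresponding surface integrals converge locally uniformly in $(X,t)$,
by~\eqref{CONV} and~\eqref{TAIL}.

Dividing by the positive solution $H$, we define
\begin{equation}\label{GEN}
\G G(X):=\frac{(J-\partial_t)(GH)}{H}(X)
=-\partial_tG(X)+\PV\int\big(G(Y)-G(X)\big)\frac{H(Y)}{H(X)}K(X-Y)\,dY .
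\end{equation}
We apply $\G$ to {\em admissible} functions, namely functions of class $C^1$
which are $C^2$ along each $\partial E_t$ and satisfy $G=O(b)$. For these the
integral converges, by~\eqref{TAIL}. We have
\begin{equation}\label{EQ}
\G(\partial_e\tau)=0\ \text{ for all }e\in\R^{n+1},\qquad\G\tau=-1,\qquad
\G(1/H)=\Q/H .
\end{equation}
The kernel in~\eqref{GEN} is positive, so that
\begin{equation}\label{MP}
\text{if $G$ attains at $X$ its maximum over $\{t_1\le\tau\le\tau(X)\}$, with
$t_1<\tau(X)$, then $\G G(X)\le0$.}
\end{equation}
For the same reason $\G(\Phi(G))\ge\Phi'(G)\,\G G$ if $\Phi$ is convex. Taking
$\Phi(a)=a^{1/s}$ and using Lemma~\ref{STATIC}(iii), we find
\begin{equation}\label{SUB}
\G\lambda\ge c\lambda^{-s}.
\end{equation}

We also record a local bound. Let $r\le\lambda(X)$, and suppose that the first
and second tangential derivatives of $G$ are bounded by $1$ and $1/r$ in
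$\partial E_{\tau(X)}\cap B_{c_0r}(X)$. Writing the boundary as in
Lemma~\ref{REG} and pairing opposite points of the tangent plane, we obtain
\begin{equation}\label{LOC}
\bigg|\PV\int_{B_{c_0r}(X)}\big(G(Y)-G(X)\big)\Big(\frac{H(Y)}{H(X)}\Big)^{j}K(X-Y)\,dY\bigg|
\le Cr^{-s},\qquad j=0,1.
\end{equation}

The following barrier takes care of the region in which the curvature scale
is much smaller than the distance to the origin.

\begin{lemma}\label{BARRIER}
There is $\theta=\theta(n,s)\in(0,1)$ such that every normalized solution has
an admissible function $W$ on $\D$ with
$$ \frac b2\le W\le b,\qquad\G W\le C_\star\ \text{ in }\D,\qquad
\G W<0\ \text{ in }\NN:=\{X\in\D:\lambda\le\theta b\},$$
where $C_\star$ depends only on $n$ and $s$.
\end{lemma}

\begin{proof}
Where $\lambda\le b$, we have $|\G b|\le C\lambda^{-s}$, by~\eqref{LOC} and a
dyadic summation of~\eqref{TAIL}. In view of~\eqref{SUB}, we can fix $C_0\ge1$
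such that $\G(b-C_0\lambda)\le-2\lambda^{-s}$ there. Let
$\Theta:[0,\infty)\to[1/2,1]$ be smooth, with $\Theta(a)=1-a$ for $a\le1/4$,
and set
$$ W:=b\,\Theta(C_0\lambda/b).$$

Let $X\in\NN$. The function $W-(b-C_0\lambda)$ is at most $C_0\lambda$, and it
vanishes where $C_0\lambda\le b/4$. If $\theta$ is small, it vanishes near $X$
and, by~\eqref{LIP}, on $\partial E_{\tau(X)}\cap B_{cb(X)}(X)$, with $c$
independent of $\theta$. On the rest of $\partial E_{\tau(X)}$ we have
$\lambda(Y)H(Y)=\lambda(Y)^{1-s}\le C|X-Y|^{1-s}$, again by~\eqref{LIP}.
Therefore, at $X$,
$$ \G W\le-2\lambda^{-s}+C\lambda^sb^{-2s}\le(-2+C\theta^{2s})\lambda^{-s}<0$$
if $\theta$ is small. We fix such a $\theta$.

If $X\notin\NN$, then $\lambda(X)$ and $b(X)$ are comparable,
by~\eqref{GROW}. Lemmas~\ref{REG} and~\ref{SCALE} give
$|\partial_tH|=|JH|\le C\lambda^{-1-2s}$, hence $|\partial_tW|\le Cb^{-s}$.
They also show that $W/C$ satisfies the assumption of~\eqref{LOC} with
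$r=\lambda(X)$. Finally, $|W(Y)-W(X)|\le C|X-Y|$ outside
$B_{c_0\lambda(X)}(X)$. Thus $|\G W|\le Cb^{-s}$ at $X$, by~\eqref{TAIL}.
\end{proof}

We deduce a weak Harnack inequality whose constant does not depend on how
large the curvature is in the unit ball. Its first step uses a barrier driven
by an ordinary differential equation, a device taken from~\cite{Sil}. We set
$\eta:=b^{-n-1-s}$ and, using~\eqref{GROW}, we fix $T_1=T_1(n,s)$ such that
$\tau>-T_1$ in $\D\cap\overline{B_4}$.

\begin{lemma}\label{HARNACK}
Let $E_t$ be normalized and $T>T_1$. Let $G$ be admissible in
$\{-T\le\tau\le0\}$, with $G\ge0$ and $\G G\le0$. Then
$$ \int_{\{-T<\tau<-T_1\}}G\eta\,dX\le C_T\inf_{\D\cap\overline{B_1}}G,$$
where $C_T$ depends only on $n$, $s$ and $T$.
\end{lemma}

\begin{proof}
Let $r:=\min\{\lambda(X),1\}$. In $B_1(X)$ the first two derivatives of $\eta$
are bounded by $C\eta(X)$, and $\eta(Y)-\eta(X)\ge-\eta(X)$ everywhere. Hence,
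by~\eqref{CONV}, \eqref{LOC} and Lemma~\ref{STATIC}(iii),
$$ (J-\partial_t)\eta\ge\big(c\lambda^{-1-s}-Cr^{-s}\big)\eta\ge-C_1\eta,$$
that is, $\G(\eta/H)\ge-C_1\eta/H$. By~\eqref{CONV}, we also have
$\int_{\partial E_t}\eta^2\,dY\le C_2$. We define
$$ P(t):=\int_{\partial E_t}GH\eta\,dY,\qquad m'=P-(C_1+C_2)m,\qquad m(-T)=0.$$
The function $P$ is continuous, by~\eqref{TAIL}, and $m\ge0$. We claim that
\begin{equation}\label{LOW}
U:=G-m(\tau)\,\eta/H\ge0\qquad\text{in }\{-T\le\tau\le0\}.
\end{equation}
If not, since $\eta/H\le Cb^s\eta\to0$ at infinity, $U$ has a negative minimum
at a point $X$ with $\tau(X)>-T$. There $\partial_tU\le0$. Moreover
$|X-Y|\le b(X)b(Y)$, so that $K(X-Y)\ge\eta(X)\eta(Y)$. Consequently
$$ \G U(X)\ge\frac{\eta(X)}{H(X)}\int\big(U(Y)-U(X)\big)H(Y)\eta(Y)\,dY
>\frac{\eta(X)}{H(X)}\,(P-C_2m).$$
On the other hand, $\G U\le(m'+C_1m)\eta/H=(P-C_2m)\eta/H$. This contradiction
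proves~\eqref{LOW}.

Let $M$ be the integral in the statement, which we may assume to be positive.
By the coarea formula, $M=\int_{-T}^{-T_1}P\,dt$, and so $m\ge c_TM$ in
$[-T_1,0]$. Outside $\NN$ we have $1/H\ge\theta^s$. Thus~\eqref{LOW} gives
$G\ge2c'M$ in $(\D\cap B_4)\setminus\NN$, for some $c'=c'(n,s,T)>0$.

It follows that $c'M(2-W)-G$ is nonpositive outside $\NN\cap B_4$, since
$W\ge2$ outside $B_4$. In $\NN$ this function has positive image under $\G$.
By~\eqref{MP}, it has no positive maximum. Hence $G\ge c'M(2-W)$, and
$W\le\sqrt2$ in $\D\cap\overline{B_1}$.
\end{proof}

We now turn to the main argument. Let $\mathcal C$ be the recession cone of
$E_t$, that is, the set of vectors $e$ with $E_t+e\subseteq E_t$. It does not
depend on $t$. Indeed, a recession direction at one time is such at all
earlier times, and it persists for a short time, by~\eqref{BALL} applied to
balls centered along a ray. It also passes to the limit, because
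$\overline{E_t}=\bigcap_{t'<t}\overline{E_{t'}}$.

Fix a unit vector $e\in\mathcal C$, and set
$$ w:=-e\cdot\nu\ge0,\qquad g:=\partial_e\tau=\frac wH .$$
We first show that
\begin{equation}\label{SLOW}
g=O(b^\gamma)\ \text{ in }\D,\quad\text{for every }\gamma>0.
\end{equation}
This is true for $\gamma=s$, by~\eqref{GROW}. It suffices to prove that, if it
holds for some $\gamma\in(0,s]$, then it holds for
$\gamma':=\frac{2n+3}{2n+4}\,\gamma$. In this step the constants may depend on
the solution and on $\gamma$.

Let $X\in\D\setminus\NN$, with $R:=|X|$ large, so that $\lambda(X)$ is
comparable to $R$. Let $\mathcal U\subset\D$ be the backward neighborhood of $X$
given by Lemma~\ref{REG} with $r=\lambda(X)$. In $\mathcal U$, the functions
$H$ and $|\tau|$ are comparable to $R^{-s}$ and $R^{1+s}$ respectively,
by Lemma~\ref{REG}, \eqref{GROW} and~\eqref{EARLY}. We blow down by the factor
$\epsilon R$, with $\epsilon$ small and independent of $X$, so that
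$\mathcal U$ is sent into $\{-T<\tau<-T_1\}\cap B_C$ for a fixed $T$. Then
Lemma~\ref{HARNACK} gives
\begin{equation}\label{AVG}
\int_{\mathcal U}g\,dX\le Cg(0)R^{n+1}.
\end{equation}

Now regard $\hat w:=R^sw$, which is comparable to $g$ in $\mathcal U$, as a
function of the rescaled graph coordinates $(x/R,t/R^{1+s})$. These range in an
$(n+1)$-dimensional cylinder of size comparable to $1$. We have
$\hat w\le CR^\gamma$, and the $C^k$ norms of $\hat w$ in space are at most
$C_kR^s$. Let $\delta:=\gamma/(2n+2)$. By interpolation, with $k$ large, the
$C^2$ norm of $\hat w$ in space is at most $CR^{\gamma+\delta}$.

On the concentric cylinder of half the size, the equation $\partial_tw=Jw$ gives
the same bound for the time derivative of $\hat w$. Here the far part of $Jw$ is
estimated by~\eqref{TAIL}, since $w=gH\le Cb^\gamma H$. So $\hat w$ has
Lipschitz constant at most $CR^{\gamma+\delta}$, and it exceeds $\hat w(X)/2$ on
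a cylinder of size $c\,\hat w(X)R^{-\gamma-\delta}$. From~\eqref{AVG} we get
$$ \hat w(X)^{n+2}\le CR^{(n+1)(\gamma+\delta)}=CR^{(n+2)\gamma'}.$$
We have proved that $g\le C'W^{\gamma'}$ in $\D\setminus\NN$, for some $C'$.

For $\epsilon>0$, the function $g-C'W^{\gamma'}-\epsilon W$ tends to $-\infty$
at infinity and is negative outside $\NN$. In $\NN$ it has positive image under
$\G$, because $\G(W^{\gamma'})\le\gamma'W^{\gamma'-1}\G W<0$. By~\eqref{MP} it
is nonpositive. Letting $\epsilon\to0$ completes the proof of~\eqref{SLOW}.

Next we show that
\begin{equation}\label{CONST}
g\text{ is constant in }\D .
\end{equation}
Suppose not, and let $\gamma\in(0,1)$. By~\eqref{SLOW}, the upper
semicontinuous function
$$ R\longmapsto R^{-\gamma}\operatorname*{osc}_{\D\cap\overline{B_R}}g$$
attains a positive maximum on $[1,\infty)$. We blow down by the maximizing
radius and compose $g$ with an affine function. This produces a normalized
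solution and a function $\tilde g$ such that $\G\tilde g=0$, whose minimum and
maximum in $\D\cap\overline{B_1}$ are $0$ and $1$, and whose oscillation in
$\D\cap\overline{B_R}$ is at most $R^\gamma$ for $R\ge1$. Since
$R^\gamma-1\le\gamma R$, both $\tilde g$ and $1-\tilde g$ are at least
$-\gamma b$.

Let $T:=T_1+1$, and let $W$ be the barrier of the rescaled solution. The
functions
$$ G_1:=\tilde g+2\gamma\big(W+C_\star(\tau+T)\big),\qquad
G_2:=1-\tilde g+2\gamma\big(W+C_\star(\tau+T)\big)$$
satisfy the assumptions of Lemma~\ref{HARNACK}, by~\eqref{EQ} and
Lemma~\ref{BARRIER}. Their infima in $\D\cap\overline{B_1}$ are at most
$C\gamma$, and $G_1+G_2\ge1$. Therefore
\begin{equation}\label{SMALL}
\int_{-T}^{-T_1}\!\int_{\partial E_t}\eta H\,dY\,dt
=\int_{\{-T<\tau<-T_1\}}\eta\,dX\le C\gamma,
\end{equation}
with $C$ depending only on $n$ and $s$. For $t\in[-T,-T_1]$ we have
$B_4\subseteq E_t$. By Lemma~\ref{SPEED} and~\eqref{GROW}, a point of
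$\partial E_t$ closest to the origin lies in $B_C$ and has $c\le\lambda\le C$.
By Lemma~\ref{REG} and~\eqref{GROW}, the left-hand side of~\eqref{SMALL} is
then at least $c(n,s)$. This is a contradiction for small $\gamma$,
and~\eqref{CONST} is proved.

Since the time at which we normalized is arbitrary, for every $e\in\mathcal C$
there is a constant $a(e)\ge0$ such that
$$ -e\cdot\nu=a(e)H\qquad\text{on }\partial E_t,\text{ for all }t.$$
Let $V:=\mathcal C\cap(-\mathcal C)$, which is the space of vectors $e$ with
$e\cdot\nu\equiv0$. Then $E_t=V\times F_t$. If $\mathcal C=V$, the sets $F_t$
contain no ray and (a) holds.

Otherwise there is $v\in\mathcal C\cap V^\perp$ with $a(v)=1$. Then
$\partial_v\tau=1$, which means that $F_t=F+tv$ for a fixed set $F$. Since the
sets $E_t$ exhaust $\R^{n+1}$ by Lemma~\ref{SIZE}, and $v\cdot\nu<0$, the set
$F$ is the supergraph of an entire smooth convex function $u$. For every
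$e\in\mathcal C$ we have $e-a(e)v\in V$. Hence the recession cone of $F$ is a
single ray, that is, $u(x)/|x|\to+\infty$. Finally, in graph coordinates
$\tau(x,y)=(y-u(x))/|v|$, and the upper bound for $u$ follows
from~\eqref{GROW} at the points $(x,0)$.~\hfill$\Box$

\section{Proof of Theorem~\ref{BOWL}}

By Theorem~\ref{MAIN}, it is enough to find a suitable unbounded ancient
solution. We obtain it by blowing up at the tips of long ellipsoids.

Let $E^\epsilon_0:=\{(x,y)\in\R^n\times\R:|x|^2+\epsilon^2y^2<1\}$, with
$\epsilon$ small. By the main theorem of~\cite{JL1}, a smooth bounded set is
the initial datum of a unique classical solution, smooth for $t>0$, whose
existence time is locally uniform under $C^2$ perturbations of the datum. Let
$E^\epsilon_t$ be the maximal such solution. It is rotationally symmetric, by
uniqueness. By~\cite{CNR}, the level set evolution of a bounded convex set is
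unique and convex. By comparison it coincides with $E_t^\epsilon$, which is
therefore convex.

By~\eqref{BALL}, $B_{1/2}\subseteq E^\epsilon_t$ for $t\le t_\star=t_\star(n,s)$.
In this range, and away from $t=0$, Lemmas~\ref{SPEED} and~\ref{REG} bound all
the derivatives of $\partial E^\epsilon_t$. If the maximal time were at most
$t_\star$, the boundaries would converge smoothly at that time and the solution
could be continued. Hence $E^\epsilon_t$ exists on $[0,t_\star]$.

For $a\in(0,1)$ let $P_a:=(0,-\sqrt{1-a^2}/\epsilon)$. As $\epsilon\to0$, the
sets $E_0^\epsilon-P_a$ converge locally to the cylinder $\{|x|<a\}$. For small
$\epsilon$, \eqref{BALL} thus gives $P_a\in E_t^\epsilon$ for $t\le ca^{1+s}$. On
the other hand, as long as $P_a\in E^\epsilon_t$, the boundary points closest to
$P_a$ have $H\ge ca^{-s}$, by Lemma~\ref{STATIC}(i). Hence
$P_a\notin E_t^\epsilon$ for $t\ge Ca^{1+s}$.

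Fix $a$ such that $t_2:=Ca^{1+s}\le t_\star$, and let $t_1:=c(a/2)^{1+s}$.
Between the times $t_1$ and $t_2$, the lowest point of $\partial E_t^\epsilon$ on
the axis travels at least $|P_a-P_{a/2}|\ge c/\epsilon$. So $H\ge c/\epsilon$
at this point, at some time $t_\epsilon\in[t_1,t_2]$.

We translate this point and time to the origin, and we rescale so that $H=1$
there. The rescaled solutions are defined on intervals which exhaust
$(-\infty,0]$. At time $0$ they have normal $-e_{n+1}$ at the origin and contain
longer and longer segments of the positive vertical axis. By
Lemmas~\ref{STATIC}(i) and~\ref{SPEED}, they contain a ball of radius $c$ inside
$B_1$ and satisfy $H\le C(1+|X|)$ on any given bounded time interval, for small
$\epsilon$. By~\eqref{BALL}, their boundaries pass within distance
$C|t|^{1/(1+s)}$ of the origin.

By Lemma~\ref{REG}, a subsequence converges locally uniformly in time and locally
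smoothly in space. The curvatures converge as well, since $K$ is integrable at
infinity. The limit is a rotationally symmetric convex ancient solution, with
$H=1$ and $\nu=-e_{n+1}$ at the origin at time $0$, and $e_{n+1}$ is a recession
direction. The space $V$ of Theorem~\ref{MAIN} is invariant under $O(n)$ and
orthogonal to $e_{n+1}$. As the limit is not a halfspace, $V=\{0\}$. We are
therefore in case (b), with $v$ a multiple of $e_{n+1}$, and $H=-v\cdot\nu$ at
the origin gives $v=e_{n+1}$.~\hfill$\Box$

\section{Proof of Theorem~\ref{PLANE}}

A strip of width $d$ has curvature $\psi(d):=\kappa d^{-s}$, so its width evolves
by $d'=-2\psi(d)$. This settles case (a) of Theorem~\ref{MAIN}. In case (b) we
have $V=\{0\}$, and we may assume that $v=e_2$. It remains to prove that two
convex translating solutions with velocity $e_2$ differ by a translation. We
show that a translation makes their ends asymptotic to each other, and then we
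use the maximum principle.\medskip

For large $y$ we write $E_0=\{-f_-(y)<x<f_+(y)\}$ and $d:=f_++f_-$. The
functions $f_\pm$ are concave and increasing, and $f'_\pm\to0$. If $H_\pm(y)$
denotes the curvature at the two boundary points of height $y$, the equation
$H=-e_2\cdot\nu$ reads
\begin{equation}\label{TR}
f_\pm'=\frac{H_\pm}{\sqrt{1-H_\pm^2}} .
\end{equation}
The set $E_0$ contains a ball of radius $d(y)/4$ centered at height $y$, so
$H_\pm\le Cd^{-s}$ by Lemma~\ref{SPEED}. Conversely, with $\lambda=H_\pm^{-1/s}$,
Lemma~\ref{STATIC}(i) gives $c\lambda\le d(y+\lambda)\le d(y)+o(1)\lambda$. Hence
$f'_\pm$ is comparable to $d^{-s}$. Set
$$ \ell:=y^{\frac1{1+s}},\qquad\alpha:=\frac s{1+s},\qquad\text{so that }\
\ell^{-s}=y^{-\alpha}.$$
Integrating and using Lemma~\ref{REG}, we find that, for large $y$, $f_\pm$ is
comparable to $\ell$, $f_\pm'$ is comparable to $y^{-\alpha}$, and
$|f_\pm^{(k)}|\le C_k\ell^{1-k}$. In this section the constants may depend on the
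solutions.

We shall use the following consequence of interpolation on intervals of length
$\ell$. If $\phi=O(y^p)$ and $\phi^{(k)}=O(y^q\ell^{-k})$ for all $k$, with $q$
independent of $k$, then
\begin{equation}\label{INT}
\phi^{(k)}=O(y^{p+\delta}\ell^{-k})\qquad\text{for all }k\ge1\text{ and }\delta>0.
\end{equation}

As in~\cite{BFV,FV}, let $\mathcal F(a):=\int_0^a(1+z^2)^{-\frac{n+1+s}2}dz$, and
put $q(z):=\int_0^1f_+'(y+\mu z)\,d\mu$. Integrating first along horizontal
lines, we get
\begin{equation}\label{GRAPH}\begin{split}
H_+(y)={}&\int_0^{y/2}\frac{\mathcal F(q(-z))-\mathcal F(q(z))}{z^{1+s}}\,dz
+\int_{|z|<y/2}\int_{f_+(y)+f_-(y+z)}^\infty K(x,z)\,dx\,dz\\
&+\frac12\int_{|z|>y/2}\int_\R\big(1-2\chi_{E_0}(f_+(y)+x,y+z)\big)K(x,z)\,dx\,dz,
\end{split}\end{equation}
and similarly for $H_-$. Below, $\|\cdot\|$ is the supremum on $[y/2,3y/2]$.

We first compare~\eqref{GRAPH} with the same formula for the strip
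$\{-f_-(y)<x<f_+(y)\}$, with $y$ frozen. Splitting the integral at $z=\ell$, the
first term is $O(\ell^{-s}\|f_+'\|+\ell^{1-s}\|f_+''\|)$. The second terms differ
by $O(\ell^{-s}\|f_-'\|)$, and the third ones by $O(\ell y^{-1-s})$.
Applying~\eqref{INT} to $f'_\pm$ and using~\eqref{TR}, we obtain
$f'_\pm=\psi(d)(1+O(y^{-\alpha/2}))$. Therefore
\begin{equation}\label{ASY}
d^{1+s}=2(1+s)\kappa y\,\big(1+O(y^{-\alpha/2})\big),\qquad
f_\pm'=\big(c_1+o(1)\big)y^{-\alpha},
\end{equation}
with the same $c_1=c_1(s)>0$ for both signs. This gives the asymptotic formula
for $u$.

Now let $\tilde E_t$ be a second solution, and set
$\phi_\pm:=f_\pm-\tilde f_\pm$. Assume that
\begin{equation}\label{IND}
\phi_\pm=O(y^\gamma)\qquad\text{for some }\gamma\in\big(-1,\tfrac1{1+s}\big].
\end{equation}
We subtract the two formulas~\eqref{GRAPH}, and estimate the three terms in
turn.

The function $\mathcal F(q)-\mathcal F(\tilde q)$ is bounded by $\|\phi_+'\|$, and
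its derivative by $\|\phi_+''\|+C\|\phi_+'\|/\ell$. So the first terms differ by
$O(\ell^{-s}\|\phi'_+\|+\ell^{1-s}\|\phi_+''\|)$.

The difference of the second terms is
$$ -\int_0^1\!\!\int_{|z|<y/2}K(a_\mu(z),z)\big(\phi_+(y)+\phi_-(y+z)\big)\,dz\,d\mu,$$
where $a_\mu(z)$ interpolates linearly between $\tilde f_+(y)+\tilde f_-(y+z)$
and $f_+(y)+f_-(y+z)$, and is comparable to $\ell$. Replacing $\phi_-(y+z)$ with
$\phi_-(y)$ costs $O(\ell^{-s}\|\phi_-'\|)$. Replacing $a_\mu(z)$ with $a_\mu(0)$
costs $O(y^{\gamma-1-\alpha})$, since $|a_\mu(z)-a_\mu(0)|\le Cy^{-\alpha}|z|$.
Extending the integral to all $z\in\R$ costs $O(y^{\gamma-1-s})$. What remains is
exactly $\psi(d)-\psi(\tilde d)$.

The third terms differ by $O(y^{\gamma-1-s})$, by~\eqref{IND}. Altogether,
\begin{equation}\label{DIFF}
H_\pm-\tilde H_\pm=\psi(d)-\psi(\tilde d)
+O\big(\ell^{-s}\|\phi'\|+\ell^{1-s}\|\phi''\|+y^{\gamma-1-\alpha}\big),
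\end{equation}
where $\phi=(\phi_+,\phi_-)$. Also, by~\eqref{TR},
$\phi'_\pm=(1+O(y^{-2\alpha}))(H_\pm-\tilde H_\pm)$.

We use~\eqref{DIFF} twice. Applying~\eqref{INT} to $\phi$, we first get
$\phi'=O(y^{\gamma-1+\delta})$ for all $\delta>0$. Applying~\eqref{INT} to
$\phi'$, we then see that the error in~\eqref{DIFF} is
$O(y^{\gamma-1-\alpha/2})$. Let $S:=\phi_++\phi_-$ and $A:=\phi_+-\phi_-$.
By~\eqref{ASY}, $2\psi(d)-2\psi(\tilde d)=-\alpha Sy^{-1}(1+O(y^{-\alpha/2}))$.
Hence
\begin{equation}\label{ODE}
(y^\alpha S)'=O\big(y^{\alpha+\gamma-1-\alpha/2}\big),\qquad
A'=O\big(y^{\gamma-1-\alpha/2}\big).
\end{equation}

Choose $\delta_1\in(0,\alpha/2)$ such that none of the numbers
$\gamma_j:=\frac1{1+s}-j\delta_1$ equals $0$ or $-\alpha$. The
bound~\eqref{IND} holds for $\gamma_0$. By~\eqref{ODE}, it passes from $\gamma_j$
to $\gamma_{j+1}$ as long as $\gamma_{j+1}>0$.

At the first step with $\gamma_{j+1}<0$, we find that $S=O(y^{\gamma_{j+1}})$ and
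$A=A_\infty+O(y^{\gamma_{j+1}})$. A horizontal translation of $\tilde E_0$ makes
$A_\infty=0$ and leaves $S$ unchanged. The iteration then continues as long as
$\gamma_{j+1}>-\alpha$.

At the first step with $\gamma_{j+1}<-\alpha$, we find that $A=o(y^{-\alpha})$ and
$S=(S_\infty+o(1))y^{-\alpha}$. By~\eqref{ASY}, a vertical translation of
$\tilde E_0$ now achieves $\phi_\pm=o(y^{-\alpha})$.

Since $\tilde f_\pm'$ is comparable to $y^{-\alpha}$, this means that
$u(x)-\tilde u(x)\to0$ as $|x|\to\infty$. If $u\not\equiv\tilde u$, the difference
attains a nonzero global maximum or minimum. Then $E_0$ and a vertical translate
of $\tilde E_0$ are nested and touch at a point. There they have the same normal,
hence the same curvature. As $K>0$, the two sets coincide. So $u-\tilde u$ is a
nonzero constant, which is a contradiction.~\hfill$\Box$

\appendix

\section{Proof of Lemma~\ref{REG}}\label{APP}

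We treat the linearized equation as a perturbation of the fractional heat
equation, as is done for compact hypersurfaces in~\cite{JL1,JL2}.

Let $r=1$. By Lemmas~\ref{STATIC}(i) and~\ref{SPEED}, $H\le C$ on
$\partial E_t\cap B_1$ for $t\in[-1,0]$. Since $E_0\subseteq E_t$,
Lemma~\ref{STATIC}(ii) shows that the normals of $\partial E_t$ near the origin
are uniformly close to $e_{n+1}$. Thus, given $\sigma\in(0,1/10)$, after zooming
in by a factor depending on $n$, $s$ and $\sigma$ we have, for $t\in[-1,0]$,
\begin{equation}\label{FLAT}
E_t=\{x_{n+1}<f(x,t)\}\ \text{ in }B_1'\times(-1,1),\qquad f(0,0)=0,\qquad
|\nabla f|+|\partial_tf|\le\sigma .
\end{equation}
This property is preserved when we zoom in further around interior points of the
graph.

Let $\zeta$ be an even cutoff supported in $(-1/4,1/4)$ and equal to $1$ near
$0$. For $z\in\R$ and $\omega\in S^{n-1}$ we set
$$ \mathsf Df(x,z,\omega):=\frac{f(x+z\omega)-f(x)}z,\qquad
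\T\Psi(x):=\frac12\int_{S^{n-1}}\!\int_0^\infty
\frac{\Psi(x,-z,\omega)-\Psi(x,z,\omega)}{z^{1+s}}\,\zeta(z)\,dz\,d\omega .$$
We split $K$ by means of the product of $\zeta(|x|)$ and an even vertical cutoff,
equal to $1$ in $[-1/4,1/4]$ and supported in $(-1/2,1/2)$. For $|x|<1/2$ we
obtain
\begin{equation}\label{FEQ}
-\partial_tf=\sqrt{1+|\nabla f|^2}\;H,\qquad
H=\T[\mathcal F(\mathsf Df)]+\Gamma(x,f(x,t),t),
\end{equation}
where $\Gamma(\cdot,t)$ is the convolution of $\frac12-\chi_{E_t}$ with the smooth
part of $K$. All the space derivatives of $\Gamma$ are bounded.

Fix $\beta\in(s,1)$, and let $\|\cdot\|_a$ be the supremum in time of the $C^a$
norm in space. For functions of $(x,z,\omega)$ the norm is taken in $(x,z)$, with
$|z|<1/4$, uniformly in $\omega$. When $x$ is moved by $h$, the numerator in $\T$
changes by at most $C\|\Psi\|_\beta\min\{z,|h|\}^\beta$. Hence
\begin{equation}\label{TEST}
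\|\T\Psi\|_{k+\beta-s}\le C_k\|\Psi\|_{k+\beta}.
\end{equation}
The operator $\Lambda:=\T\mathsf D$ is a positive multiple of
$(-\Delta)^{\frac{1+s}2}$, plus an operator which is bounded on each H\"older
space. The Schauder estimate for the fractional heat equation, see
e.g.~\cite{MP}, gives
\begin{equation}\label{SCH}
\|\phi\|_{k+1+\beta}\le C_k\big(\|(\partial_t+\Lambda)\phi\|_{k+\beta-s}
+\|\phi\|_{k+\beta-s}\big)
\end{equation}
for compactly supported $\phi$ on $\R^n\times[-1,0]$ with $\phi(\cdot,-1)=0$.

We claim that, under~\eqref{FLAT}, for each $k\ge0$ there is $\delta_k>0$ such that
\begin{equation}\label{STEP}
\|\nabla f\|_{k+\beta}\le\delta_k\text{ in }B_1'\times[-1,0]
\quad\Longrightarrow\quad
\|\nabla f\|_{k+1+\beta}\le C_k\text{ in }B'_{1/16}\times[-\tfrac12,0].
\end{equation}
Let $\tilde f:=f(\cdot+he_i)$, with $0<h<1/8$, and $\varphi:=(\tilde f-f)/h$.
By~\eqref{FEQ}, in $B'_{1/4}$,
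$$ -\partial_t\varphi=\sqrt{1+|\nabla\tilde f|^2}\;\T[a\,\mathsf D\varphi]
+p\cdot\nabla\varphi+p_0,\qquad
a:=\int_0^1\mathcal F'\big(\mu\mathsf D\tilde f+(1-\mu)\mathsf Df\big)\,d\mu .$$
Here $p$ is $H$ times an average of $\xi/\sqrt{1+|\xi|^2}$ over the segment joining
$\nabla f$ and $\nabla\tilde f$, and $p_0$ comes from the difference quotient of
$\Gamma$. Since $\mathcal F'(0)=1$, we have
$$ \|a-1\|_{k+\beta}+\|p\|_{k+\beta-s}\le C_k\delta_k,\qquad
\|\varphi\|_{k+\beta}+\|p_0\|_{k+\beta-s}\le C_k.$$
Let $\chi$ be a cutoff supported in $B'_{1/8}\times(-1,0]$ and equal to $1$ in
$B'_{1/16}\times[-\frac12,0]$. We have
$\chi\,\mathsf D\varphi=\mathsf D(\chi\varphi)-\varphi(x+z\omega)\,\mathsf D\chi$,
and the last term is bounded in $C^{k+\beta}$. Therefore, by~\eqref{TEST},
$$ \|(\partial_t+\Lambda)(\chi\varphi)\|_{k+\beta-s}
\le C_k\delta_k\|\chi\varphi\|_{k+1+\beta}+C_k .$$
The norm on the right is finite, so it can be absorbed in~\eqref{SCH} when
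$\delta_k$ is small. Letting $h\to0$ proves~\eqref{STEP}.

To start the iteration, let
$\mathsf d(x,t):=\min\{\frac12-|x|,(t+2^{-1-s})^{1/(1+s)}\}$ on
$\overline{B'_{1/2}}\times[-2^{-1-s},0]$. We claim that $\mathsf d\,|D^2f|\le1$ if
$\sigma$ is small. If not, we zoom in at a maximum point of $\mathsf d\,|D^2f|$, at
the scale $\delta/|D^2f|\le\delta\mathsf d$, where $\delta$ is a fixed small
multiple of $\delta_0$. The new function satisfies~\eqref{FLAT}, with
$|D^2f|\le2\delta$ and $|D^2f(0,0)|=\delta$. Thus~\eqref{STEP} applies with $k=0$,
and interpolation gives $\delta\le C\sigma^{\beta/(1+\beta)}$. This is false for
small $\sigma$, which proves the claim.

Once $\|\nabla f\|_{k+\beta}$ is bounded near $(0,0)$, a further zoom makes it
smaller than $\delta_k$, since $\sigma$ can be taken arbitrarily small at small
scales. By~\eqref{STEP} and induction, all the derivatives of $\partial E_0$ at the
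origin are bounded. The same argument applies at every point of
$\partial E_t\cap B_{1/2}$, with $t\in[-1/2,0]$, of the original solution, because
$H\le C$ there. This gives the bounds for $f$ in a cylinder independent of $k$. The
bounds for $H$ follow from~\eqref{FEQ} and~\eqref{TEST}.~\hfill$\Box$

\end{document}
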